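\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\defnword}[1]{\textbf{#1}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Int}{\mathbb{Z}}
\newcommand{\Rat}{\mathbb{Q}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\conv}{\operatorname{conv}}

\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
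\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{notation}[subsubsection]{Notation}
\newtheorem{construction}[subsubsection]{Construction}

\begin{document}
\title{Rational chain connectedness and the graph of Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over every algebraically closed field of positive characteristic, there are smooth projective varieties that are rationally chain connected but not rationally connected. More precisely, we find smooth complete intersections on which any two points are joined by a chain of at most five lines, and on which every rational curve is a line. One can even arrange for every curve of gonality up to a prescribed bound to be a line, in a dimension that depends neither on the bound nor on the characteristic. The examples are cut out on the graph of Frobenius by equations of bounded bidegree, and their curves are classified by a descent on the base $p$ digits of the exponents in a parameterization.
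\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This article answers, in the negative, the question of whether a smooth projective rationally chain connected variety in positive characteristic has to be rationally connected.

\subsection{Rational curves and chains of rational curves}

Let $X$ be a projective variety over an algebraically closed field $k$. Recall that $X$ is \emph{rationally connected} if there are a variety $Y$ and a morphism $u:\PP^1\times Y\to X$ such that
\[
\PP^1\times\PP^1\times Y\to X\times X,\qquad (s,t,y)\mapsto (u(s,y),u(t,y))
\]
is dominant. It is \emph{rationally chain connected} if, over every algebraically closed extension of $k$, two general points lie on a connected union of rational curves. The cone over a smooth plane cubic has the second property and not the first. For \emph{smooth} varieties in characteristic $0$, however, the two are equivalent, by a fundamental theorem of Koll\'ar, Miyaoka and Mori~\cite{KMM1}; see also~\cite[IV.3.10]{Kollar}. We show that this theorem fails in every positive characteristic.

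\begin{introthm}[Corollary~\ref{cor:main}]
\label{introthm:main}
There is an integer $n_0$ with the following property: For every $n\ge n_0$ and every algebraically closed field $k$ of positive characteristic, there exists a smooth projective variety of dimension $n$ over $k$ that is rationally chain connected but not rationally connected.
\end{introthm}

\begin{remark}
For smooth projective varieties in characteristic $p$ one has implications
\[
\text{separably rationally connected}\;\Rightarrow\;\text{rationally connected}\;\Rightarrow\;\text{rationally chain connected}.
\]
It has long been known that the first cannot be reversed: Shioda's unirational Fermat surfaces of general type~\cite{Shioda} are counterexamples. The gap has been studied by Shen~\cite{Shen}, and Waldron and Witaszek~\cite{WW} recently found a smooth Fano fourfold in characteristic $2$ that is not separably rationally connected. Such examples are detected by differential forms or by coherent cohomology, and these invariants do not obstruct inseparable families of rational curves. We know of no earlier example showing that the second implication is strict.
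\end{remark}

\begin{remark}
Chain connectedness is the conclusion of several general theorems in characteristic $p$. It holds for smooth Fano varieties by~\cite{Campana,KMM2}, and for globally $F$-regular varieties by work of Jovinelly, Lehmann and Riedl~\cite{JLR}. Theorem~\ref{introthm:main} shows that smoothness alone is not enough to upgrade this conclusion to rational connectedness. Our examples have ample canonical bundle, or are products of such varieties with projective spaces, so they say nothing about these two classes themselves.
\end{remark}

\subsection{Curves of small gonality}

In our examples we can describe all the rational curves, and indeed all the curves of bounded gonality.

\begin{introthm}[Lines and conics, Theorem~\ref{thm:examples}]
\label{introthm:examples}
Let $\ell$ be $2$ or $5$. There are integers $N>r$ such that, for every $\gamma\ge 1$ and every algebraically closed field $k$ of positive characteristic, there exists a smooth complete intersection $X\subset\PP^N_k$ of codimension $r$ with the following properties:
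\begin{enumerate}
\item Any two points of $X$ are joined by a chain of at most $\ell$ lines in $X$.
\item If $\ell=5$, every curve in $X$ of gonality at most $\gamma$ is a line. If $\ell=2$, every such curve is a line or a conic.
\item The pairs of points that lie on a common curve in $X$ of gonality at most $\gamma$ are not dense in $X\times X$.
\end{enumerate}
\end{introthm}

\begin{remark}
The case $\ell=2$ shows that the theorem of Koll\'ar, Miyaoka and Mori already fails for chains of two lines. Since a curve of genus $g$ has gonality at most $g+1$, assertion (3) also shows that $X$ is not connected by curves of any genus $g<\gamma$, in the sense of Gounelas~\cite{Gounelas}. Note that $\dim X$ does not depend on $\gamma$.
\end{remark}

The varieties are easy to write down. For a power $q$ of $p$ and a vector $x$, let $x^{(q)}$ be obtained by raising the coordinates of $x$ to the $q$-th power. Given forms $F=(F_1,\ldots,F_r)$ of bidegree $(e,e)$ on $\PP^N\times\PP^N$, set
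\[
X_{F,q}=\{x\in\PP^N:\;F(x^{(q)},x)=0\}.
\]
Call a curve $\Gamma\subset X_{F,q}$ \emph{isotropic} if $F(x^{(q)},x')=0$ for \emph{all} pairs of points $x,x'\in\Gamma$. We take $N$ to be a fixed multiple of $r$, and $r$ to be large; the values are given in Section~\ref{sec:conventions}. In \S~\ref{subsec:sparse} we define an open and dense condition on $F$, independent of $q$, which we call \emph{sparseness}. The main work lies in the next result.

\begin{introthm}[Isotropy, Theorem~\ref{thm:isotropy}]
\label{introthm:isotropy}
For every $\gamma\ge1$ there is an integer $f_0$ such that, if $F$ is sparse and $q=p^f$ with $f\ge f_0$, then every curve in $X_{F,q}$ of gonality at most $\gamma$ is isotropic.
\end{introthm}

\begin{remark}
The closest earlier work is that of Cheng~\cite{Cheng}, in whose terminology $X_{F,q}$ is a complete intersection of $r$ hypersurfaces of profile $e+et$. He shows that the number of conditions for such a variety to contain a linear space depends only on the profile, and not on $q$. This is the source of our lines. He also shows that the general such variety is unirational once $N$ is large enough in terms of $e$ and $r$. Our varieties lie below that range, and the new point is the \emph{non-existence} of curves of arbitrary degree. Riedl and Woolf~\cite{RW} prove non-existence results for rational curves on complete intersections in characteristic $p$, but these concern general equations of the given degrees, and do not apply to uniruled varieties such as ours.
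\end{remark}

\begin{remark}
The dimension $n_0$ is explicit but enormous, and our proof gives no value for $f_0$. We do not know if there are surfaces or threefolds as in Theorem~\ref{introthm:main}.
\end{remark}

\subsection{Strategy of the proof of Theorem~\ref{introthm:isotropy}}

Consider a rational curve $x(z)$ in $X_{F,q}$, and write the exponents of $z$ in base $p$. The digits that occur occupy some interval of positions. Its left end measures the inseparability of $x$, and its right end measures the degree. Passing from $x$ to $x^{(q)}$ shifts the interval by $f$.

In an ultraproduct along which $f\to\infty$, every interval determines a \emph{field} of functions, and the fields attached to an interval and to its shift are linearly disjoint over the field attached to their overlap. This is shown in Section~\ref{sec:digits}.

For each interval we then look at the smallest linear space that contains $x$ and is defined over the corresponding field. Suppose that this space has small dimension. We show that it stays small when we delete either the lowest $f$ or the highest $f$ positions: Otherwise, linear disjointness would produce a large grid of zeros of $F$, and sparseness forbids this. Each deletion increases the dimension of the locus of $x$, and a Hilbert function estimate shows that this can happen only a few times. So after a bounded number of steps the linear space is constant, however large the degree of the curve was. The same estimate then gives isotropy. The two consequences of sparseness used here are proved in Section~\ref{sec:zeros}, and the descent is carried out in Section~\ref{sec:classification}.

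\section{Conventions}
\label{sec:conventions}

Varieties and curves are reduced and irreducible. The \defnword{gonality} of a curve $\Gamma$ over an algebraically closed field $k$ is the least degree of $k(\Gamma)$ over a subfield of the form $k(z)$; we do not ask for separability. We use the same symbol for a linear subspace, or a subvariety, and for its base-change to a larger field.

Fix $\ell\in\{2,5\}$, and set
\[
e=99,\quad h=(e+1)^2,\quad C=\frac{\ell h}{\ell-1},\quad T=(2C)^{16},\quad M=\binom{T+e-1}{e}^2,\quad r=M^2+1,\quad N=Cr.
\]
Thus $C=20000$ if $\ell=2$ and $C=12500$ if $\ell=5$. In both cases we have
\begin{equation}\label{eqn:numerics}
\binom{e+2}{3}=166650>8C.
\end{equation}

\section{Complete intersections on the graph of Frobenius}

In this section, $k$ is an algebraically closed field. Whenever $q$ appears, $k$ has characteristic $p>0$ and $q$ is a power of $p$.

\subsection{The varieties}

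\begin{definition}[Systems]
A \defnword{system} over $k$ is an $r$-tuple $F=(F_1,\ldots,F_r)$ of forms $F_a(y,x)$ of bidegree $(e,e)$ on $k^{N+1}\times k^{N+1}$. We write $X_{F,q}\subset\PP^N$ for the closed subscheme cut out by the forms $F_a(x^{(q)},x)$, which have degree $e(q+1)$. A subvariety $Z\subset\PP^N$ is \defnword{isotropic} if $F(x^{(q)},x')=0$ for all $x,x'\in Z(k)$.
\end{definition}

\begin{lemma}
\label{lem:smooth}
For a general system $F$, the scheme $X=X_{F,q}$ is a smooth irreducible complete intersection of dimension $N-r$, and it is not isotropic.
\end{lemma}
\begin{proof}
The map $x\mapsto(x^{(q)},x)$ is a closed immersion $\PP^N\to\PP^N\times\PP^N$, and $\mathcal{O}(e,e)$ is very ample. So $X$ is a general linear section of codimension $r$ of some projective embedding of $\PP^N$, and the first assertion is Bertini's theorem.

The homogeneous ideal of $X$ is generated by its $r$ equations, so it contains no non-zero form of degree less than $e(q+1)$. Suppose that $X$ is isotropic. For $x\in X(k)$, the form $F_a(x^{(q)},-)$ has degree $e$ and vanishes on $X$, so it is zero. Its coefficients are thus forms of degree $eq$ in $x$ that vanish on $X$, and so they are zero as well. This gives $X=\PP^N$, which is absurd.
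\end{proof}

\subsection{Chains of lines}

\begin{proposition}
\label{prop:chains}
For any system $F$, any two points of $X_{F,q}(k)$ are joined by a chain of at most $\ell$ lines in $X_{F,q}$.
\end{proposition}
\begin{proof}
For vectors $u,v$ we have $(su+tv)^{(q)}=s^qu^{(q)}+t^qv^{(q)}$, and therefore
\[
F_a\bigl((su+tv)^{(q)},su+tv\bigr)=\sum_{0\le i,j\le e}s^{qi+j}t^{q(e-i)+(e-j)}G_{a,i,j}(u,v),
\]
where $G_{a,i,j}$ is a form of bidegree $(qi+j,\,q(e-i)+(e-j))$. The forms $G_{a,e,e}$ and $G_{a,0,0}$ are the equations of $X_{F,q}$ at $u$ and at $v$. The other $(h-2)r$ forms have positive degree in both $u$ and $v$, and we will call them \emph{mixed}.

Fix $y_0,y_\ell\in X_{F,q}(k)$. We need a point $(y_1,\ldots,y_{\ell-1})\in(\PP^N)^{\ell-1}$ such that each $y_s$ satisfies the $r$ equations of $X_{F,q}$, and each pair $(y_{s-1},y_s)$, for $1\le s\le\ell$, satisfies the mixed equations. Together these form a section of a direct sum of line bundles on $(\PP^N)^{\ell-1}$. It suffices to show that the top Chern class of this sum is non-zero in the Chow ring
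\[
\Int[H_1,\ldots,H_{\ell-1}]/(H_1^{N+1},\ldots,H_{\ell-1}^{N+1}).
\]
This class is a product of linear forms with non-negative coefficients. So it is enough to assign each equation to an unknown in which it has positive degree, in such a way that no unknown receives more than $N$ equations.

Set $m=hr/(\ell-1)$, so that $m\ge 2r$ and $N=hr+m$. Assign the equations of $X_{F,q}$ at $y_s$ to $y_s$. For $1\le s\le\ell-1$, we have $(s-1)m\le hr-m\le(h-2)r$. Assign $(s-1)m$ of the mixed equations for $(y_{s-1},y_s)$ to $y_{s-1}$, and the rest to $y_s$. Assign all the mixed equations for $(y_{\ell-1},y_\ell)$, of which there are at most $(\ell-1)m$, to $y_{\ell-1}$. Then $y_s$ receives at most
\[
r+\bigl((h-2)r-(s-1)m\bigr)+sm\le hr+m=N
\]
equations.
\end{proof}

\subsection{Sparse systems}
\label{subsec:sparse}

\begin{definition}[Coranks]
For subspaces $A,B\subset k^{N+1}$, let $\cS(A,B)=\Sym^e(A^\vee)\otimes\Sym^e(B^\vee)$ be the space of forms of bidegree $(e,e)$ on $A\times B$. The \defnword{corank} $c_F(A,B)$ is the codimension in $\cS(A,B)$ of the span of the restrictions of $F_1,\ldots,F_r$.
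\end{definition}

Thus a set of zeros of $F$ in $A\times B$ imposes at most $c_F(A,B)$ independent conditions on $\cS(A,B)$.

\begin{definition}[Sparseness]
A system $F$ is \defnword{sparse} if, for all non-zero subspaces $A,B\subset k^{N+1}$ of dimension at most $T$, we have
\[
c_F(A,B)\le C(\dim A+\dim B).
\]
It is \defnword{$q$-sparse} if in addition $c_F(B^{(q)},B)\le C\dim B$ for all such $B$. Here $B^{(q)}=\{x^{(q)}:x\in B\}$.
\end{definition}

\begin{remark}[Change of field]
\label{rem:base_change}
Sparseness makes sense in any characteristic. It asks for certain closed subschemes of products of Grassmannians to be empty, so it is preserved when $k$ is replaced by an algebraically closed extension. It is also a first-order condition on the coefficients of $F$, so it passes to ultraproducts.
\end{remark}

\begin{proposition}
\label{prop:sparse}
For every $q$, a general system is $q$-sparse.
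\end{proposition}
\begin{proof}
We have to consider the following finitely many projective families $\mathcal{G}$ of pairs of subspaces, for $1\le a,b\le T$:
\begin{itemize}
\item $\mathcal{G}=\Gr(a,N+1)\times\Gr(b,N+1)$, parameterizing the pairs $(A,B)$; here we set $d=a+b$.
\item $\mathcal{G}=\Gr(b,N+1)$, parameterizing the pairs $(B^{(q)},B)$; here we set $d=b$.
\end{itemize}
In each case $\dim\mathcal{G}\le dN$. Set $c=Cd+1$. We must show that a general $F$ has corank less than $c$ at every point of $\mathcal{G}$.

Let $m\le M$ be the dimension of $\cS(A,B)$ for $(A,B)\in\mathcal{G}$. We can assume that $c\le m$. For a fixed pair, restriction is a linear surjection from the space of systems onto the space $\cS(A,B)^r$ of $m\times r$ matrices. The matrices of rank at most $m-c$ have codimension
\[
c(r-m+c)\ge cr-M^2=dN+1>\dim\mathcal{G}.
\]
Hence the systems with corank at least $c$ somewhere on $\mathcal{G}$ form a proper closed subset.
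\end{proof}

\section{Zeros of sparse systems}
\label{sec:zeros}

In this section, $\kk\subset\Omega$ are algebraically closed fields of any characteristic, and $F$ is a sparse system over $\kk$. By a \defnword{subfield} we will mean an algebraically closed subfield of $\Omega$ containing $\kk$.

\subsection{Loci and spans}

\begin{notation}
Given $x\in\PP^N(\Omega)$ and a subfield $E$, write $Z_E(x)\subset\PP^N$ for the smallest closed subset defined over $E$ that contains $x$. Write $W_E(x)\subset\Omega^{N+1}$ for the smallest subspace defined over $E$ that contains the line $x$, and $w_E(x)$ for its dimension.
\end{notation}

\begin{remark}
\label{rem:loci}
The locus $Z_E(x)$ is geometrically irreducible of dimension $\trdeg_EE(x)$, and its affine cone spans $W_E(x)$. The integer $w_E(x)$ is the dimension of the $E$-span of the coordinates of $x$.

If $E'\subset E$, then $Z_E(x)\subset Z_{E'}(x)$ and $W_E(x)\subset W_{E'}(x)$. The second inclusion is an equality exactly when $W_E(x)$ is defined over $E'$. If it is strict, then so is the first, and so $\dim Z_{E'}(x)>\dim Z_E(x)$.
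\end{remark}

\subsection{A dichotomy for spans}

\begin{proposition}
\label{prop:dichotomy}
Let $E_1,E_2$ be subfields that are linearly disjoint over a common subfield $E_0$. Suppose that $x,y\in\PP^N(\Omega)$ satisfy $F(y,x)=0$, and that $w$ is an integer with
\[
w_{E_1}(x)\le w,\qquad w_{E_2}(y)\le w,\qquad(2Cw+1)w\le T.
\]
Then $w_{E_0}(x)\le 2Cw^2$ or $w_{E_0}(y)\le 2Cw^2$.
\end{proposition}
\begin{proof}
Set $t=2Cw+1$, and suppose that both $w_{E_0}(x)$ and $w_{E_0}(y)$ exceed $(t-1)w=2Cw^2$. We will build a $t\times t$ grid of zeros of $F$.

Let $D$ be the tensor product over $E_0$ of $t$ copies of $E_2$ and $t$ copies of $E_1$. It is a domain, since $E_0$ is algebraically closed. For $1\le i,j\le t$, let $A_i$ be the base-change of $W_{E_2}(y)$ to $\Frac D$ along the $i$-th copy of $E_2$, and let $B_j$ be the base-change of $W_{E_1}(x)$ along the $j$-th copy of $E_1$. Set
\[
A_{\ne i}=\sum_{i'\ne i}A_{i'},\qquad B_{\ne j}=\sum_{j'\ne j}B_{j'}.
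\]

Fix $(i,j)$. Let $D_{ij}$ be the tensor product of the $2t-2$ factors other than the $i$-th copy of $E_2$ and the $j$-th copy of $E_1$. By linear disjointness, we have an injection of domains
\[
D=(E_2\otimes_{E_0}E_1)\otimes_{E_0}D_{ij}\hookrightarrow\Omega\otimes_{E_0}D_{ij}.
\]
Let $L_{ij}$ be the fraction field of the target. Over $L_{ij}$ we have $y\in\PP(A_i)$ and $x\in\PP(B_j)$. The fields $\Omega$ and $\Frac D_{ij}$ are linearly disjoint over $E_0$ within $L_{ij}$. Therefore, the coordinates of $x$ span a space of dimension $w_{E_0}(x)>(t-1)w$ over $\Frac D_{ij}$. As $B_{\ne j}$ is defined over $\Frac D_{ij}$ and has dimension at most $(t-1)w$, it does not contain $x$. For the same reason, $A_{\ne i}$ does not contain $y$.

Choose an algebraically closed extension $L$ of $\Frac D$ and embeddings $L_{ij}\hookrightarrow L$ over $\Frac D$. Let $(y_{ij},x_{ij})$ be the resulting images of $(y,x)$. They are zeros of $F$, since $F$ is defined over $E_0$. Choose a linear form $\lambda_{ij}$ that vanishes on $A_{\ne i}$ but not at $y_{ij}$, and a linear form $\mu_{ij}$ that vanishes on $B_{\ne j}$ but not at $x_{ij}$. The form $\lambda_{ij}^e\otimes\mu_{ij}^e$ is non-zero at $(y_{ij},x_{ij})$ and vanishes at the other $t^2-1$ points of the grid. So the grid imposes $t^2$ independent conditions on $\cS(\sum_iA_i,\sum_jB_j)$. Both sums have dimension at most $tw\le T$, and sparseness gives $t^2\le 2Ctw$. This contradicts the choice of $t$.
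\end{proof}

\subsection{A bound for the dimension of loci}

The next lemma is a weak form of an inequality of Matolcsi and Ruzsa~\cite{MR}, which extends Freiman's lemma. We include the short proof. Write $eS$ for the set of sums of $e$ elements of $S$, with repetitions allowed.

\begin{lemma}
\label{lem:sumset}
If $S\subset\Rat^d$ is a set of $n$ points whose affine span has dimension at least $3$, then
\[
|eS|\ge(n-3)\binom{e+2}{3}\ge\frac n4\binom{e+2}{3}.
\]
\end{lemma}
\begin{proof}
The second inequality holds because $n\ge4$. For the first, a general linear projection reduces us to the case $d=3$.

Let $S_4\subset S$ be the vertex set of a non-degenerate tetrahedron of least volume, so that $S\cap\conv(S_4)=S_4$. Suppose that we have $S_m\subsetneq S$ with $S\cap\conv(S_m)=S_m$. Choose $v\in S\smallsetminus S_m$ such that $\conv(S_m\cup\{v\})$ is minimal under inclusion, and set $S_{m+1}=S_m\cup\{v\}$. Since $v$ is a vertex of $\conv(S_{m+1})$, minimality gives $S\cap\conv(S_{m+1})=S_{m+1}$. So we can continue until we reach $S_n=S$.

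We have $|eS_4|=\binom{e+3}{3}\ge\binom{e+2}{3}$. At each later step, $v$ lies strictly beyond the plane of some facet of $\conv(S_m)$. Choose three affinely independent points of $S_m$ on this facet. The sums of $e$ terms taken from these three points and $v$, with $v$ appearing at least once, are pairwise distinct and do not lie in $eS_m$. There are $\binom{e+2}{3}$ of them, and the lemma follows.
\end{proof}

\begin{proposition}
\label{prop:dimension}
Suppose that $x,y\in\PP^N(\Omega)$ satisfy $F(y,x)=0$, and that $E$ is a subfield with $w_E(x)\le T$ and $w_E(y)\le T$. Then $\trdeg_EE(y,x)\le2$.
\end{proposition}
\begin{proof}
Scale $x$ and $y$ so that each has a coordinate equal to $1$. Let $U\subset\Omega$ be the $E$-span of the products $y_ix_j$, and set $n=\dim_EU$. Since $U$ contains $1$ and all the coordinates of $x$ and $y$, both $w_E(x)$ and $w_E(y)$ are at most $n$. Let $U^e$ be the span of the $e$-fold products of elements of $U$. View $A=W_E(y)$ and $B=W_E(x)$ as subspaces of $E^{N+1}$. Evaluation at $(y,x)$ is a surjection $\cS(A,B)\to U^e$ that kills every $F_a$, so that
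\begin{equation}\label{eqn:upper}
\dim_EU^e\le c_F(A,B)\le 2Cn.
\end{equation}

Suppose that $d=\trdeg_EE(y,x)\ge3$, and choose a transcendence basis $u_1,\ldots,u_d$ among the coordinates. Take the lexicographic monomial valuation on $E(u_1,\ldots,u_d)$, and extend it to a valuation $v$ on the finite extension $E(y,x)$. The value group of $v$ embeds in $\Rat^d$, and its residue field is $E$. It follows that every finite dimensional $E$-subspace of $E(y,x)$ has exactly as many values on its non-zero elements as its dimension. Thus $S=v(U\smallsetminus\{0\})$ has $n$ elements, and $\dim_EU^e\ge|eS|$. As $S$ contains $0$ and a basis of $\Rat^d$, Lemma~\ref{lem:sumset} and~\eqref{eqn:numerics} give $\dim_EU^e>2Cn$. This contradicts~\eqref{eqn:upper}.
\end{proof}

\section{Fields of functions with prescribed digits}
\label{sec:digits}

Fix a non-principal ultrafilter $\cU$ on the positive integers; `almost all $n$' will refer to $\cU$. For each $n$, fix an algebraically closed field $k_n$ of characteristic $p_n>0$ and an integer $f_n\ge n$, and set $q_n=p_n^{f_n}$.

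\subsection{The fields}

\begin{construction}[An ultraproduct]
\label{const:ultraproduct}
Set $P_n=k_n[z^{1/p_n^\infty}]$ and $K_n=\Frac P_n$, and let $\overline K_n$ be an algebraic closure of $K_n$. Consider the fields
\[
\kk=\prod_{\cU}k_n\;\subset\;\KK=\prod_{\cU}K_n\;\subset\;\prod_{\cU}\overline K_n.
\]
The first and the last are algebraically closed. Let $\Omega$ be the algebraic closure of $\KK$ in the last. The formula $\sigma((a_n))=(a_n^{q_n})$ defines an automorphism of all three fields, and hence also of $\Omega$.

The integers form a convex subgroup of the ordered group $\prod_{\cU}\Int$. Let $\Theta$ be the quotient, which is a totally ordered group, and let $\phi\in\Theta$ be the class of $(f_n)$. Then $\phi>0$.
\end{construction}

\begin{construction}[Prescribing digits]
For $i,j\in\Int$, let $R_n(i,j)\subset P_n$ be the space of polynomials in $z^{p_n^i}$ whose degree in $z$ is at most $p_n^j$. For $\alpha,\beta\in\Theta$, set
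\[
R[\alpha,\beta]=\bigcup\;\prod_{\cU}R_n(i_n,j_n)\subset\KK,
\]
where the union is over all representatives $(i_n)$ of $\alpha$ and $(j_n)$ of $\beta$. The union is directed, and $R_n(i,j)\cdot R_n(i,j)\subset R_n(i,j+1)$, so this is a $\kk$-algebra. Let $E[\alpha,\beta]$ be the algebraic closure in $\Omega$ of its fraction field.

We refer to any pair $J=[\alpha,\beta]$ as an \defnword{interval}, even when $\alpha>\beta$, and we also write $E_J$ for $E[\alpha,\beta]$. We write $[\alpha',\beta']\subset[\alpha,\beta]$ if $\alpha\le\alpha'$ and $\beta'\le\beta$.
\end{construction}

\begin{remark}
\label{rem:basic}
The following properties are immediate from the construction:
\begin{enumerate}
\item If $J'\subset J$, then $E_{J'}\subset E_J$.
\item If $\alpha>\beta$, then $E[\alpha,\beta]=\kk$.
\item We have $\sigma E[\alpha,\beta]=E[\alpha+\phi,\beta+\phi]$.
\end{enumerate}
\end{remark}

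\begin{remark}
The use of ultraproducts of Frobenius maps is familiar from the model theory of difference fields~\cite{Hrushovski}, as is the idea of singling out functions of limited height~\cite{CH}. Splitting an equation along a basis over a field of $p$-power powers, as in the next proof, is a standard device over function fields; see for instance~\cite{Voloch}. From model theory we will need only {\L}o\'s's theorem.
\end{remark}

\subsection{Linear disjointness}

\begin{proposition}
\label{prop:disjoint}
If $\alpha\le\alpha'$ and $\beta\le\beta'$, then $E[\alpha,\beta]$ and $E[\alpha',\beta']$ are linearly disjoint over $E[\alpha',\beta]$.
\end{proposition}
\begin{proof}
Suppose that we have a relation $\sum_{l=1}^ma_lb_l=0$, where $b_l\in R[\alpha',\beta']$, and where the $a_l\in R[\alpha,\beta]$ are not all zero. Choose representatives $(i'_n)$ of $\alpha'$ and $(j_n)$ of $\beta$ such that, for almost all $n$ and all $l$, we have
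\[
b_{l,n}\in k_n[z^{p_n^{i'_n}}],\qquad\deg a_{l,n}\le p_n^{j_n}.
\]
The ring $P_n$ is free over $k_n[z^{p_n^{i'_n}}]$, with basis the monomials $z^s$ for $s\in\Int[1/p_n]$ with $0\le s<p_n^{i'_n}$. The coordinates of $a_{l,n}$ in this basis lie in $R_n(i'_n,j_n)$. For almost all $n$, we can choose a basis element at which some $a_{l,n}$ has a non-zero coordinate. Taking that coordinate in the relation gives a non-trivial linear relation among the $b_l$ with coefficients in $R[\alpha',\beta]$.

Clearing denominators, we see that $\Frac R[\alpha,\beta]$ and $\Frac R[\alpha',\beta']$ are linearly disjoint over $\Frac R[\alpha',\beta]$. In particular, they are algebraically independent over it, and so $E[\alpha,\beta]$ and $E[\alpha',\beta']$ are algebraically independent over $E[\alpha',\beta]$. Over an algebraically closed field, algebraic independence implies linear disjointness~\cite[\S 2.6]{FJ}.
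\end{proof}

\subsection{Supports}

\begin{proposition}
\label{prop:support}
Let $a$ be a finite subset of $\Omega$ that is not contained in $\kk$. There is an interval $J$ such that, for every interval $J'$, we have $a\subset E_{J'}$ if and only if $J\subset J'$.
\end{proposition}
\begin{proof}
The field $E_{J'}$ is the algebraic closure of a subfield of $\KK$. So it contains an element of $\Omega$ if and only if it contains the coefficients of its minimal polynomial over $\KK$. We can therefore assume that $a\subset\KK$. Since $\Theta$ is totally ordered, it is then enough to treat a single element $u\in\KK\smallsetminus\kk$.

For almost all $n$ the function $u_n$ is non-constant. Write it uniquely as $u_n=g_n/g'_n$, where $g_n,g'_n\in P_n$ generate the unit ideal and $g'_n$ is monic. Let $i_n$ be the largest integer such that $g_n$ and $g'_n$ are polynomials in $z^{p_n^{i_n}}$, and let $j_n$ be the smallest integer such that both have degree at most $p_n^{j_n}$. Let $J$ be the interval given by the classes of $(i_n)$ and $(j_n)$. Clearly $u\in E_J$.

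Conversely, suppose that $u\in E_{J'}$. Then there are an integer $D\ge1$ and representatives $(i'_n),(j'_n)$ for the endpoints of $J'$ such that, for almost all $n$, we have an equation
\[
\sum_{l=0}^Dc_{l,n}u_n^l=0,\qquad c_{l,n}\in R_n(i'_n,j'_n),\qquad c_{0,n}c_{D,n}\ne0.
\]
It follows that $g_n$ divides $c_{0,n}$ and $g'_n$ divides $c_{D,n}$, so that $j_n\le j'_n$. Moreover, $u_n$ is purely inseparable of degree at most $D$ over $k_n(z^{p_n^{i'_n}})$, and so it lies in $k_n(z^{p_n^{i'_n-D}})$. Its reduced expression as a fraction in that field is again $g_n/g'_n$, whence $i_n\ge i'_n-D$. Since $D$ does not depend on $n$, we get $J\subset J'$.
\end{proof}

\begin{definition}[Supports of subspaces]
Let $\Lambda\subset\Omega^{N+1}$ be a subspace that is not defined over $\kk$. Applying Proposition~\ref{prop:support} to the entries of its reduced echelon basis gives an interval $J$ such that $\Lambda$ is defined over $E_{J'}$ if and only if $J\subset J'$. We call $J$ the \defnword{support} of $\Lambda$.
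\end{definition}

\section{Classifying curves of small gonality}
\label{sec:classification}

\subsection{The descent}

We keep the notation of Section~\ref{sec:digits}.

\begin{proposition}
\label{prop:descent}
Let $F$ be a sparse system over $\kk$, and let $x\in\PP^N(\Omega)\smallsetminus\PP^N(\kk)$ satisfy $F(\sigma x,x)=0$. Then:
\begin{enumerate}
\item $w_{\kk}(x)\le T$;
\item $Z=Z_{\kk}(x)$ is a curve, and $F$ vanishes on $\sigma(Z)\times Z$.
\end{enumerate}
\end{proposition}
\begin{proof}
For an interval $J$, write $W_J$ and $Z_J$ for $W_{E_J}(x)$ and $Z_{E_J}(x)$. Set $w_m=(2C)^{2^m-1}$. Then $w_0=1$ and $w_{m+1}=2Cw_m^2$. We also have $w_4\le T$, and $(2Cw_m+1)w_m\le T$ for $m\le3$.

Suppose that (1) is false, so that no $W_J$ of dimension at most $T$ is defined over $\kk$. Let us say that an interval $J$ has \emph{level $m$} if
\[
\dim W_J\le w_m,\qquad\dim Z_J\ge m,\qquad J\text{ is the support of }W_J.
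\]
The support of the line $x$ has level $0$.

Suppose that $J=[\alpha,\beta]$ has level $m\le3$. By Proposition~\ref{prop:disjoint}, the fields $E_1=E_J$ and $E_2=\sigma E_J$ are linearly disjoint over $E_0=E[\alpha+\phi,\beta]$. Also, $w_{E_2}(\sigma x)=w_{E_1}(x)\le w_m$. Proposition~\ref{prop:dichotomy} now shows that one of
\[
w_{E_0}(x)=\dim W_{[\alpha+\phi,\beta]},\qquad w_{E_0}(\sigma x)=w_{\sigma^{-1}E_0}(x)=\dim W_{[\alpha,\beta-\phi]}
\]
is at most $w_{m+1}$. Choose $I\in\{[\alpha+\phi,\beta],\,[\alpha,\beta-\phi]\}$ with $\dim W_I\le w_{m+1}$.

If $m\le2$, let $J'\subset I$ be the support of $W_I$, so that $W_{J'}=W_I$. Since $\phi>0$, we have $J\not\subset J'$, and so $W_J$ is not defined over $E_{J'}$. By Remark~\ref{rem:loci}, $\dim Z_{J'}>\dim Z_J$. Thus $J'$ has level $m+1$.

Iterating, we can assume that $J$ has level $3$. We still have an interval $I$ as above, with $\dim W_I\le w_4\le T$. Set
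\[
E=\begin{cases}\sigma E_J&\text{if }I=[\alpha+\phi,\beta],\\ E_J&\text{if }I=[\alpha,\beta-\phi].\end{cases}
\]
In either case $E$ contains both $E_I$ and $\sigma E_I$, by Remark~\ref{rem:basic}. So $w_E(x)$ and $w_E(\sigma x)$ are at most $T$, and Proposition~\ref{prop:dimension} gives $\trdeg_EE(\sigma x,x)\le2$. But $\dim Z_J\ge3$ is the transcendence degree over $E$ of $E(\sigma x)$ in the first case, and of $E(x)$ in the second. This contradiction proves (1).

Since $w_{\kk}(\sigma x)=w_{\kk}(x)\le T$, we can now apply Proposition~\ref{prop:dimension} with $E=\kk$ to get $\trdeg_{\kk}\kk(\sigma x,x)\le2$. Let $[\alpha,\beta]$ be the support of the line $x$. The support of $\sigma x$ is $[\alpha+\phi,\beta+\phi]$, so $\sigma x$ is not defined over $E[\alpha,\beta]$. In particular, it is not algebraic over $\kk(x)$. Therefore
\[
1\le\trdeg_{\kk}\kk(x)<\trdeg_{\kk}\kk(\sigma x,x)\le2.
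\]
This shows that $Z$ is a curve, and that $(\sigma x,x)$ is a generic point over $\kk$ of the irreducible surface $\sigma(Z)\times Z$. Assertion (2) follows.
\end{proof}

\subsection{Isotropy}

\begin{theorem}
\label{thm:isotropy}
For every $\gamma\ge1$ there is an integer $f_0$ with the following property: Let $k$ be an algebraically closed field of characteristic $p>0$, let $F$ be a sparse system over $k$, and let $q=p^f$ with $f\ge f_0$. Then every curve $\Gamma\subset X_{F,q}$ of gonality at most $\gamma$ is isotropic, and its affine cone spans a subspace of dimension at most $T$.
\end{theorem}
\begin{proof}
If not, then for every $n$ we have a counterexample $(k_n,F_n,q_n,\Gamma_n)$ with $q_n=p_n^{f_n}$ and $f_n\ge n$. Apply Construction~\ref{const:ultraproduct} to these data. By Remark~\ref{rem:base_change}, the $F_n$ define a sparse system $F$ over $\kk$.

Present $k_n(\Gamma_n)$ as an extension of $k_n(z)$ of degree at most $\gamma$, and embed it in $\overline K_n$. The generic point of $\Gamma_n$ gives a point $x_n\in\PP^N(\overline K_n)\smallsetminus\PP^N(k_n)$ whose coordinate ratios have degree at most $\gamma$ over $K_n$. As this bound is uniform, the $x_n$ define a point $x\in\PP^N(\Omega)\smallsetminus\PP^N(\kk)$. It satisfies $F(\sigma x,x)=0$, so Proposition~\ref{prop:descent} applies.

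By its first assertion, for almost all $n$ the cone over $\Gamma_n$ lies in a subspace of dimension at most $T$. Next, choose finitely many homogeneous equations over $\kk$ for $Z=Z_{\kk}(x)$, represent them by sequences of equations over the $k_n$, and let $Z_n\subset\PP^N_{k_n}$ be the closed sets that these define. For almost all $n$ the point $x_n$ lies on $Z_n$, so that $\Gamma_n\subset Z_n$. By the second assertion, $F(\sigma y,y')=0$ for all $y,y'\in Z(\kk)$. {\L}o\'s's theorem now shows that, for almost all $n$, we have $F_n(y^{(q_n)},y')=0$ for all $y,y'\in Z_n(k_n)$. So, for almost all $n$, the curve $\Gamma_n$ is not a counterexample.
\end{proof}

\begin{proposition}[Isotropic curves]
\label{prop:lines}
Suppose that $F$ is $q$-sparse, and that $\Gamma$ is an isotropic curve whose affine cone spans a subspace $B$ of dimension $b\le T$. If $\ell=5$, then $\Gamma$ is a line. If $\ell=2$, then it is a line or a conic.
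\end{proposition}
\begin{proof}
Let $H$ be the value at $e$ of the Hilbert function of $\Gamma$. The curve $\Gamma^{(q)}=\{x^{(q)}:x\in\Gamma\}$ is the conjugate of $\Gamma$ under an automorphism of $k$. So it has the same Hilbert function, and its cone spans $B^{(q)}$. The product $\Gamma^{(q)}\times\Gamma$ consists of zeros of $F$ and imposes $H^2$ conditions on $\cS(B^{(q)},B)$. Therefore
\[
H^2\le c_F(B^{(q)},B)\le Cb.
\]

The non-zero linear forms on $B$ have $b$ distinct orders of vanishing at a smooth point of $\Gamma$. Their $e$-fold products have at least $e(b-1)+1$ distinct orders, so $H\ge99b-98$. The function $(99b-98)^2/b$ is increasing for $b\ge2$. It exceeds $13200$ at $b=3$, and equals $22201$ at $b=4$.

If $\ell=5$, then $C=12500$, and we get $b=2$. If $\ell=2$, then $C=20000$, and we get $b\le3$. A plane curve of degree at least $3$ has $H\ge\binom{e+2}{2}-\binom{e-1}{2}=297$, and $297^2>3C$. So in this case $\Gamma$ has degree at most $2$.
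\end{proof}

\subsection{The main theorem}

\begin{theorem}
\label{thm:examples}
Let $\gamma\ge1$, and let $f_0$ be as in Theorem~\ref{thm:isotropy}. Let $k$ be an algebraically closed field of characteristic $p>0$, let $q=p^f$ with $f\ge f_0$, and let $F$ be a general system over $k$. Then $X=X_{F,q}$ is a smooth complete intersection of dimension $N-r$, and:
\begin{enumerate}
\item Over any algebraically closed extension of $k$, any two points of $X$ are joined by a chain of at most $\ell$ lines in $X$.
\item If $\ell=5$, every curve in $X$ of gonality at most $\gamma$ is a line. If $\ell=2$, every such curve is a line or a conic.
\item There is a proper closed subset of $X\times X$ that contains $\Gamma\times\Gamma$ for every such curve $\Gamma$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:smooth} and Proposition~\ref{prop:sparse}, $X$ is a smooth complete intersection that is not isotropic, and $F$ is $q$-sparse. Assertion (1) is Proposition~\ref{prop:chains}, and (2) follows from Theorem~\ref{thm:isotropy} and Proposition~\ref{prop:lines}. For (3), take the set of pairs $(x,x')\in X\times X$ with $F(x^{(q)},x')=0$. It is proper because $X$ is not isotropic, and it contains $\Gamma\times\Gamma$ by Theorem~\ref{thm:isotropy}.
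\end{proof}

\begin{remark}
Generality here means membership in a single dense open set of systems, so the theorem produces examples over $\overline{\mathbb{F}}_p$. The canonical bundle of $X$ is $\mathcal{O}_X(re(q+1)-Cr-1)$, which is ample as soon as $e(q+1)>C$.
\end{remark}

\begin{corollary}
\label{cor:main}
With $X$ as in Theorem~\ref{thm:examples} and $m\ge0$, the smooth projective variety $X\times\PP^m$ is rationally chain connected and is not rationally connected. If $\ell=5$, then $X$ has no rationally connected subvariety of dimension at least $2$.
\end{corollary}
\begin{proof}
Chain connectedness follows from (1) of the theorem. On a rationally connected variety of positive dimension, the pairs of $k$-points that lie on a common rational curve are dense. Rational curves have gonality $1$, so (3) shows that $X$ is not rationally connected. Neither is $X\times\PP^m$, since it surjects onto $X$.

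Suppose that $\ell=5$ and that $Y\subset X$ is a rationally connected closed subvariety of dimension at least $2$. By (2), a dense set of pairs of distinct points of $Y$ span lines contained in $Y$. So all such pairs do, and $Y$ is a linear space. It then contains a smooth conic, which contradicts (2).
\end{proof}

\end{document}
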